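# Sharp √log t superdiffusivity and scaling limits for the anisotropic KPZ, 2D Navier–Stokes and cubic Burgers equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three critical stationary SPDEs at fixed, arbitrary coupling: the two-dimensional anisotropic KPZ equation, the two-dimensional Navier–Stokes equation with thermal noise, and the one-dimensional Burgers equation with cubic flux. For each we prove that the diffusivity is asymptotic to an explicit constant times $\sqrt{\log t}$, and that the field has a Gaussian limit under the corresponding superdiffusive scaling. We also show that a quadratic counterterm makes the cubic equation converge to the KPZ/stochastic Burgers equation, although its asymmetry stays of order one.

## 1. Introduction

### 1.1 Models and results

We work on the torus of side $L$ in dimension $d$. Let $\Lambda=\{k\in\frac{2\pi}{L}\mathbb Z^d:0<|k|\le1\}$, and let $\Pi$ be the projection onto these Fourier modes. Fix $g\neq0$. Let $\xi$ be space-time white noise, $\mathbb P$ the Leray projection, and $\sigma^2=|\Lambda|/L^d$. The models are

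$$
\begin{aligned}
&\text{(AKPZ)}&&\partial_tH=\Delta H+g\Pi[(\partial_1H)^2-(\partial_2H)^2]+\sqrt2\,\Pi\xi,\\
&\text{(NS)}&&\partial_t\mathbf v=\Delta\mathbf v-g\Pi\mathbb P[(\mathbf v\cdot\nabla)\mathbf v]+\sqrt2(-\Delta)^{1/2}\Pi\mathbb P\xi,\\
&\text{(CB)}&&\partial_tu=\partial_x^2u+g\Pi\partial_x(u^3-3\sigma^2u)+\sqrt2\,\Pi\partial_x\xi .
\end{aligned}
$$

To each we attach a scalar field $u$, a current $\mathsf j$ and a constant $c$.

| Model | $d$ | $u$ | $\mathsf j$ | $c$ |
|---|---|---|---|---|
| AKPZ | 2 | $(-\Delta)^{1/2}H$ | $g[(\partial_1H)^2-(\partial_2H)^2]$ | $g^2/(8\pi)$ |
| NS | 2 | $(-\Delta)^{-1/2}\operatorname{curl}\mathbf v$ | $g\,\mathbf v_1\mathbf v_2$ | $g^2/(32\pi)$ |
| CB | 1 | $u$ | $g(u^3-3\sigma^2u)$ | $\sqrt3\,g^2/(2\pi)$ |

Write $u=L^{-d/2}\sum_{k\in\Lambda}u_ke^{ik\cdot x}$. Projected white noise, with $\mathbb E|u_k|^2=1$, is invariant, and we always start from it. The Green–Kubo diffusivity (for NS, the shear viscosity) is

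$$
D_L(t)=1+\frac1{2t}\,\mathbb E\Big|\int_0^tJ(u_s)\,ds\Big|^2,\qquad J=L^{-d/2}\int\mathsf j\,dx .
$$

**Theorem 1.** In all three models, as $\min(t,L^2)\to\infty$,
$$D_L(t)=(1+o(1))\sqrt{2c\,\log\min(t,L^2)} .$$
In particular, the diffusivity is asymptotic to $\sqrt{2c\log t}$ if $L\to\infty$ first.

Set $\tau_N=N^2/\sqrt{4c\log N}$ and $U^N(t,x)=N^{d/2}u(\tau_Nt,Nx)$.

**Theorem 2.** In all three models, let $N\to\infty$ and $L/N\to L_\infty\in(0,\infty]$. Then $U^N$, tested against Schwartz functions, converges in finite-dimensional distributions to the stationary solution of
$$\partial_tU=\Delta U+\sqrt2(-\Delta)^{1/2}\xi$$
with white-noise marginal. The limit lives on $\mathbb R^d$ if $L_\infty=\infty$. Otherwise it is the mean-zero solution on the torus of side $L_\infty$.

**Theorem 3.** Let $d=1$, $\alpha>0$, $\beta\in\mathbb R$, let $P$ be any real polynomial, and let $c$ be as for CB. Consider the stationary solution of
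$$\partial_tu=\partial_x^2u+\Pi\partial_x\big[gu^3+L^{-\alpha}P(u)+\widetilde C_Lu^2+C_Lu\big]+\sqrt2\,\Pi\partial_x\xi,$$
where, for a standard Gaussian $\mathcal Z$,
$$\widetilde C_L=\beta\sqrt{\frac{4c\log L}{L}}-\frac{L^{-\alpha}}2\,\mathbb EP''(\sigma\mathcal Z),\qquad C_L=-3g\sigma^2-L^{-\alpha}\,\mathbb EP'(\sigma\mathcal Z).$$
As $L\to\infty$, $U^L$ converges in finite-dimensional distributions to the stationary mean-zero energy (Cole–Hopf) solution on the unit torus of
$$\partial_tU=\partial_x^2U+\beta\,\partial_xU^2+\sqrt2\,\partial_x\xi .$$

We do not prove tightness in path space or a rate of convergence, and we do not treat lattice gases.

### 1.2 Previous results

**AKPZ.** For this regularisation and this diffusivity, Cannizzaro, Erhard and Toninelli [3] proved $\sqrt{\log t}$ growth in the sense of Laplace transforms, up to factors $(\log\log t)^{\pm(5+\delta)}$. They predicted a Gaussian limit, and proved one in [4] for weak coupling, $g\asymp(\log N)^{-1/2}$. In the normalisation of [3], Theorem 1 reads $D(t)\sim\lambda\sqrt{(\log t)/\pi}$.

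**NS.** The $\sqrt{\log t}$ divergence of the viscosity is a classical prediction; see Forster, Nelson and Stephen [11]. The rigorous results I know concern weak coupling (see [6]), or give a $\log\log t$ lower bound for a related lattice gas [17].

**CB.** The $\sqrt{\log t}$ law at an inflection point of the flux was predicted by Devillard and Spohn [10]. For lattice gases in this class, Quastel and Valkó [19] proved Laplace-transform bounds between $\log\log t$ and $\log t$. They name the cubic equation as the model case, and leave the exponent and the Gaussian limit open.

**Fixed coupling.** Sharp asymptotics and scaling limits are known in the $(\log t)^{2/3}$ class: for the 2D Burgers equation [8], its non-quadratic versions [7], and 2D ASEP [18]. In the $\sqrt{\log t}$ class they are known for the linear problem of a passive tracer [1]. To my knowledge, Theorems 1 and 2 are the first such results for nonlinear equations in this class.

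**KPZ universality.** The results of Hairer–Quastel [15] and Gubinelli–Perkowski [13] require the whole nonlinearity to have size $L^{-1/2}$. Theorem 3 allows a cubic term of order one, and any polynomial of size $L^{-\alpha}$.

### 1.3 Ideas

The starting point is an idea of Chen and Kusuoka [2] for $\Phi^4_3$: a higher-order nonlinearity can be taken much larger than weak universality permits, provided counterterms cancel its Wick contractions onto lower-order terms. Theorem 3 applies this to KPZ and pushes it to order one. There the remaining cubic term is critical and does not vanish, so their paracontrolled estimates do not apply. The analysis of that term also gives Theorems 1 and 2.

Resolvent recursions in the style of Yau [20] produce upper and lower bounds that formally obey $D_\pm'=c/D_\mp$ in the variable $\log t$. This flow preserves $D_+/D_-$, so an error made at microscopic scales is never forgotten. We avoid this in three steps.

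1. We define a non-explicit decay rate $\Sigma(k)$ from the resolvent, and localise its corrector to momenta much larger than $k$ (Section 4).
2. We deduce that the *same* rate applies in the presence of other slow modes (Section 5).
3. Hence $\Sigma$ solves the mode-coupling equation up to a small relative error. A convexity identity then determines $\Sigma$ (Section 6).

The diagonal/off-diagonal decomposition below comes from [20, 3], and the ansatz in Section 3 is modelled on [5, 8]. Cutting off the chaos degree is a standard graded-sector device [16]. Section 5 is a form of the two-scale expansion of homogenisation theory.

## 2. Operator estimates

### 2.1 The generator

For a tuple of momenta $q$, write $|q|^2=\sum|q_i|^2$ and $q_{\min}=\min|q_i|$. Let $p=2$ if $d=2$ and $p=3$ if $d=1$, and set $\mathcal Q_k=\{q\in\Lambda^p:\sum q_i=k\}$. All three models have the form
$$du_k=\Big(-|k|^2u_k+L^{-1}\sum_{q\in\mathcal Q_k}V(q):\!u_{q_1}\cdots u_{q_p}\!:\Big)dt+\sqrt2|k|\,dB_k .$$
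For AKPZ, NS and CB respectively, $V(q)$ equals
$$g|k|\frac{q_1^{(2)}q_2^{(2)}-q_1^{(1)}q_2^{(1)}}{|q_1||q_2|},\qquad \frac g2\,\frac{(q_1\times q_2)(|q_1|^2-|q_2|^2)}{|k||q_1||q_2|},\qquad igk .$$

Thus $|V|\le|g||k|$, and $|V|^2/|k|^2=\Theta_k(q_1)+O(|k|/|q|)$. Here $\Theta_k$ is respectively $g^2\cos^22\phi$, $\frac{g^2}4\sin^22(\phi-\phi_k)$ and $g^2$, where $\phi,\phi_k$ are the polar angles of $q_1,k$.

Each $\mathcal Q_k$ is part of a two-dimensional lattice, and all momenta are nonzero. Direct counting gives, also for $k=0$,
$$L^{-2}\#\{q\in\mathcal Q_k:|q|\le b,\ q_{\min}\le a\}\le Cab. \tag{2.1}$$
We use (2.1) repeatedly with dyadic summation. For $k\in\Lambda$ and $0<s\le1$,
$$p!\,L^{-2}\sum_{q\in\mathcal Q_k,\ |q|^2\le s}|V(q)|^2=|k|^2\big(cs+O(|k|\sqrt s)\big). \tag{2.2}$$
For $\sqrt s\le C|k|$ this follows from (2.1). Otherwise it is a Riemann sum of mesh $2\pi/L\le|k|$. Up to a boundary layer of width $O(|k|)$, its domain is an ellipse of area $\pi s/2$ if $d=2$, or $\pi s/\sqrt3$ if $d=1$. The angular means of $\Theta_k$ are $g^2/2$, $g^2/8$ and $g^2$, which gives the stated values of $c$.

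Identify the $n$-th Wiener chaos $\mathcal H_n$ with the symmetric functions in $\ell^2(\Lambda^n)$, through
$$f\mapsto(n!)^{-1/2}\sum f(k_1,\dots,k_n):\!u_{k_1}\cdots u_{k_n}\!: .$$
Points $\omega\in\Lambda^n$ are called *configurations*. Inner products are antilinear in the first argument. Let $a_k=\partial/\partial u_k$, and $a_q=\prod a_{q_i}$ for a tuple. The adjoint $a_k^*$ is Wick multiplication by $u_k$.

The generator is $\mathcal L=-S+A$, where $S$ multiplies by $|\omega|^2$. The nonlinear drift is divergence free and conserves $\sum|u_k|^2$, so $A$ is antisymmetric. Normal ordering gives $A=A_++A_0+A_-$, with
$$A_+=L^{-1}\sum_{k\in\Lambda}\sum_{q\in\mathcal Q_k}V(q)a_q^*a_k,\qquad A_-=-A_+^* .$$
If $d=2$ then $A_0=0$. For CB, $A_0=\frac{3g}{2L}\sum iK\,a_q^*a_\kappa$, summed over pairs $q,\kappa$ with common sum $K$. All these operators preserve total momentum.

Put $\|f\|_{\pm1}=\|S^{\pm1/2}f\|$. The *norm* of an operator will mean its norm from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$.

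The process is a finite-dimensional elliptic diffusion, and $A$ commutes with radial cutoffs. The usual cutoff argument therefore shows that $C_c^\infty$ is a core. Consequently $\operatorname{Re}\langle w,\mathcal Lw\rangle=-\|w\|_1^2$ on the domain of $\mathcal L$. Polynomials lie in the domains of $\mathcal L$ and $\mathcal L^*=-S-A$.

The form $\langle h,Af\rangle$ is a sum of terms
$$(\text{coefficient})\cdot\overline{(a_qh)(r)}\,(a_\kappa f)(r).$$
We call such a term a *transition* from $(\kappa,r)$ to $(q,r)$. Its coefficient is at most $C|K|/L$ in modulus, where $K=\sum q_i=\sum\kappa_i$. A *part* of $A$ is obtained by multiplying each transition by a factor $\vartheta$ with $|\vartheta|\le1$, symmetric within each of $\kappa,q,r$.

### 2.2 Parameters

Let $M\to\infty$. All constants and $o(1)$ terms are uniform in $L$. Set
$$\Gamma=(\log M)^4,\qquad\epsilon=e^{-(\log M)^2},\qquad B=M^{0.7}.$$
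Note that $M^C\epsilon^{1/4}\to0$ for every $C$. Define
$$\ell(s)=\max\{0,\log(1/s)\},\qquad\gamma(s)=\sqrt{\Gamma^2+2c\ell(s)},\qquad G(s)=s\gamma(s).$$
The function $G$ is increasing. We write $\gamma=\gamma(S)$, $G=G(S)$ and $\|f\|_*=\|G^{-1/2}f\|$.

### 2.3 Two lemmas

**Lemma 4.** Let $A',A''$ be parts of $A_+$, with factors $\vartheta',\vartheta''$, and let $0\le\psi(s)\le1/s$. On $\mathcal H_n$, the operator $A'^*\psi(S)A''$ equals multiplication by
$$\sum_{i=1}^np!\,L^{-2}\sum_{q\in\mathcal Q_{k_i}}\overline{\vartheta'}\vartheta''\,|V(q)|^2\,\psi(S-|k_i|^2+|q|^2), \tag{2.3}$$
plus an operator of norm at most $Cn^2\log2n$. In particular,
$$A_+^*S^{-1}A_+=c\,\ell(S)S+E_0,\qquad A_+^*G^{-1}A_+=G-\Gamma S+E_1, \tag{2.4}$$
where $E_0,E_1$ have norm at most $Cn^3$.

*Proof.* We have
$$(A'f)(\omega)=\frac{b_n}L\sum_{|I|=p}\vartheta'\,V(\omega_I)f(\omega/I),\qquad b_n^2=n\,p!\Big/\binom{n+p-1}p,$$
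where $\omega/I$ replaces the momenta in $I$ by their sum. Expand $\langle A'h,\psi A''f\rangle$ over pairs $I,I'$. The terms with $I=I'$ give (2.3).

The terms with $|I\cap I'|=j<p$ have total combinatorial weight at most $Cn^{1+p-j}$. Write $\omega=(x,y,y',r)$, where the two merged tuples are $q=(x,y)$ and $(x,y')$, with sums $k$ and $k'$. It remains to bound
$$L^{-2}\sum_\omega\frac{|k||f(k,y',r)|\;|k'||h(k',y,r)|}{|\omega|^2}.$$
Apply Cauchy–Schwarz with the weight $(|y'|/|y|)^a$ and its reciprocal. The two factors have the same form. With $s=|(k,y',r)|^2$ we have $|\omega|^2\ge(|q|^2+s)/4$. So the square of the first factor is at most
$$C\sum_{k,y',r}|k|^2|f(k,y',r)|^2\;L^{-2}\sum_{q\in\mathcal Q_k}\frac{|y'|^a}{|y|^a(|q|^2+s)}.$$

If $j\ge1$, take $a=1/2$. By (2.1) the normalised inner sum is at most $C|y'|^{1/2}s^{-1/4}\le C$. The whole expression is at most $C\|f\|_1^2/n$, and $n^{p-j}\le n^2$.

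If $j=0$, take $a=2$. Now $y=q$, and the normalised inner sum is at most $C|y'|^2s^{-1}\log(2s/|k|^2)$. Average over permutations of the arguments of $f$, and use
$$\sum_i|k_i|^2\log(2s/|k_i|^2)\le s\log2n .$$
The expression is then at most $Cn^{-2}\log(2n)\|f\|_1^2$, and $n^{p-1}\le n^2$. This proves the first claim.

For (2.4), take $\psi=1/s$ or $\psi=1/G$. In both cases $|\psi'(s)|\le C/s^2$. In (2.3), the terms with $|q|^2\le S$ or $|q|^2>1$ contribute $O(S)$, by (2.1). In the other terms we may replace the argument of $\psi$ by $|q|^2$, at total cost $O(S)$. By (2.2) and summation by parts, (2.3) then equals
$$S\Big(c\int_{\min(S,1)}^1\psi(s)\,ds+O(1)\Big).$$
The term $c\int\psi$ equals $c\ell(S)$ or $\gamma(S)-\Gamma$, respectively. ∎

A tuple $q$ is *balanced* if $q_{\min}\ge\epsilon|q|$. A transition is *degenerate* if at least one of the following holds:

- $q$ or $\kappa$ is unbalanced;
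- it belongs to $A_0$ and $|K|<\epsilon\max(|q|,|\kappa|)$;
- it belongs to $A_\pm$ and $|K|<\epsilon|r|$.

**Lemma 5.** Let $A'$ be a part of $A$ in which every transition has $S\ge e^{-M}$ on at least one side. Let $n\le M$.

1. On $\mathcal H_n$, the norm of $A'$ is at most $C(\sqrt M+n\sqrt{\log2n})$.
2. If all transitions of $A'$ are degenerate, this norm is at most $M^C\epsilon^{1/2}$.
3. In a non-degenerate transition between configurations that each have at least two entries, $\omega_{\min}$ changes by a factor in $[\epsilon^3,\epsilon^{-3}]$.

*Proof.* Parts of $A_-$ are handled by duality.

For a part of $A_+$ we have $|(q,r)|^2\ge(|q|^2+e^{-M})/4$. Hence $L^{-2}\sum_q|(q,r)|^{-2}\le CM$, and Lemma 4 gives claim 1. Cauchy–Schwarz also gives
$$|\langle h,A'f\rangle|^2\le Cn^3\|h\|_1^2\sum_{k,r}|k|^2|(a_kf)(r)|^2\,L^{-2}\sum_q|(q,r)|^{-2},$$
where the sums are restricted to transitions of $A'$. Over unbalanced $q$, the normalised inner sum is at most $C\epsilon M$, by (2.1). If $|k|<\epsilon|r|$, we gain $\epsilon^2$ from $|k|^2$ and lose at most a factor $n$. This gives claim 2.

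For a part of $A_0$, apply Cauchy–Schwarz separately in $q$ and $\kappa$, using
$$\sum_{q\in\Lambda^2}|q|^2\|a_qf\|^2\le2n\|f\|_1^2,\qquad\frac{|K|}L\sum_{q_1+q_2=K}|q|^{-2}\le C .$$
This gives norm at most $Cn$. The last bound improves to $C\epsilon$ over unbalanced $q$, and over $|q|>|K|/\epsilon$. Claims 1 and 2 follow.

For claim 3, the four momenta of a non-degenerate $A_0$ transition have moduli in $[\epsilon|K|/2,|K|/\epsilon]$. For $A_\pm$, the tuple $r$ is nonempty and $|K|\ge\epsilon r_{\min}$. All participating momenta have modulus at least $\epsilon|K|/2$, so both values of $\omega_{\min}$ lie in $[\epsilon^2r_{\min}/2,\,r_{\min}]$. ∎

## 3. Resolvent bounds up to powers of log M

**Lemma 6.** Fix $n\ge2$. Let $f\in\mathcal H_n$ be supported on $\{S\ge s\}$, where $s\ge e^{-M}$. There is a polynomial $v$, linear in $f$, such that
$$(S-A)v=f+A_+^*G^{-1}f+\rho,\qquad\|v\|_1+\|\rho\|_{-1}\le\Gamma\|f\|_* .$$
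It has degrees in $[n,C\log M]$ and is supported on $\{S\ge s/M\}$. Its degree-$n$ component is $G^{-1}f$.

*Proof.* Let $v_0=G^{-1}f$, $v_{j+1}=G^{-1}A_+v_j$ and $l=\lceil\log M\rceil$. Put $v=\sum_{j\le l}v_j$. The support claim holds because $A_+$ does not decrease $\sum|k_i|$.

On these degrees, $E_0$, $E_1$ and $A_0$ have norm at most $\Gamma$. So (2.4) gives
$$\|G^{1/2}v_{j+1}\|\le\|G^{1/2}v_j\|,\qquad\|\gamma v_{j+1}\|_1^2=\|A_+v_j\|_{-1}^2\le\tfrac12\|\gamma v_j\|_1^2 .$$
Hence $\|v_j\|_1\le\Gamma^{-1/2}\|f\|_*$ for every $j\le l$, and
$$\|\gamma v_l\|_1^2\le C2^{-l}\sqrt M\,\|f\|_*^2=o(1)\|f\|_*^2 .$$
By (2.4), the remainder is
$$\rho=(S-A_0)v-Gv_l-A_+v_l+\sum_{j<l}(E_1-\Gamma S)v_j .$$
Therefore $\|v\|_1+\|\rho\|_{-1}\le Cl\,\Gamma^{1/2}\|f\|_*\le\Gamma\|f\|_*$. ∎

Let $Q$ be the projection onto degrees $2\le n\le M$. Let $R$ be the inverse of $Q(S-A)Q$ on the finite-dimensional range of $Q$. Antisymmetry of $A$ gives
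$$\|Rf\|_1^2=\|R^*f\|_1^2=\operatorname{Re}\langle f,Rf\rangle\le\|f\|_{-1}^2 . \tag{3.1}$$
For $f,f'\in\mathcal H_p$ supported on $\{S\ge e^{-M}\}$, we claim that
$$|\langle f',Rf\rangle|\le2\Gamma^2\|f'\|_*\|f\|_*,\qquad\operatorname{Re}\langle f,Rf\rangle\ge\frac{\|f\|_*^2}{4\Gamma^2}. \tag{3.2}$$

Indeed, $A_+^*G^{-1}f$ has degree one, so Lemma 6 gives $Rf=v-RQ\rho$. Thus $\|Rf\|_1\le\Gamma\|f\|_*$, and
$$\langle f',Rf\rangle=\langle f',G^{-1}f\rangle-\langle R^*f',\rho\rangle .$$
This gives the first bound. Taking $f'=f$ gives $\|f\|_*^2\le2\Gamma\|f\|_*\|Rf\|_1$, which is the second.

## 4. Localised correctors

Set $j_*=\lceil(\log\log M)^2\rceil$ and
$$M_j=M\Gamma^{-20(j_*+1-j)}\quad(0\le j\le j_*),\qquad M_*=M_{j_*}=M\Gamma^{-20}.$$
Then $M_0=M^{1-o(1)}$. Define
$$m(k)=\log|k|^{-2},\qquad\mathcal K=\{k\in\Lambda:M_0\le m(k)\le M\},\qquad\Sigma_*(k)=|k|^2\sqrt{2c\,m(k)} .$$

For $k\in\mathcal K$, write $A_+u_k=J_k+J_k^c$, where $J_k$ is the restriction to $q_{\min}\ge e^B|k|$. Then
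$$\|J_k^c\|_*^2\le CBM_0^{-1/2}|k|^2=M^{0.2+o(1)}|k|^2,\qquad\|J_k\|_*^2\sim\Sigma_*(k). \tag{4.1}$$
For the first bound, use (2.1). On $|q|\le e^{2B}|k|$ we have $\gamma(|q|^2)\ge\sqrt{cM_0}$, and the remaining $q$ contribute $O(e^{-B}|k|^2)$. The second statement then follows from (2.4).

Define a cutoff $\theta=\theta_1\theta_2$ on configurations $\omega\in\Lambda^n$ by
$$\theta_1=\Big[6-\frac{10\log n}{\log M}\Big]_0^1,\qquad\theta_2=\Big[\frac2B\log\frac{\omega_{\min}}{|k|}-1\Big]_0^1,$$
where $[x]_0^1=\min(1,\max(0,x))$. Then $\theta J_k=J_k$. Also $\theta$ vanishes unless $n\le M^{0.6}$ and $\omega_{\min}\ge e^{B/2}|k|$. Define
$$\chi_k=\theta RJ_k,\qquad\Sigma(k)=|k|^2+\langle A_+u_k,\chi_k\rangle .$$

**Proposition 7.** Uniformly in $k\in\mathcal K$,
$$\Sigma(k)=\langle J_k,RJ_k\rangle+o\big(\Gamma^{-2}\Sigma_*(k)\big),\qquad\operatorname{Re}\Sigma(k)\ge\frac{\Sigma_*(k)}{5\Gamma^2},\qquad|\Sigma(k)|\le3\Gamma^2\Sigma_*(k), \tag{4.2}$$
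and $\|\chi_k\|_1^2\le(1+o(1))\operatorname{Re}\Sigma(k)$. Moreover,
$$(S-A)\chi_k=J_k+(\Sigma(k)-|k|^2)u_k+r_k+r_k' . \tag{4.3}$$
Here $r_k,r_k'$ have total momentum $k$ and degree at most $M$, $r_k$ is supported on $\{\omega_{\min}\ge e^{B/3}|k|\}$, and
$$\|r_k\|_{-1}^2\le\frac C{\log M}\operatorname{Re}\Sigma(k),\qquad\|r_k'\|_{-1}^2\le M^C\epsilon\operatorname{Re}\Sigma(k).$$

*Proof.* We have
$$\Sigma(k)-\langle J_k,RJ_k\rangle=|k|^2+\langle\theta J_k^c,RJ_k\rangle .$$
By (3.2) and (4.1), this has modulus at most $M^{0.35+o(1)}|k|^2$. The same two estimates now give (4.2). The bound on $\chi_k$ follows from (3.1).

The degree-one component of $(S-A)\chi_k$ is $\langle A_+u_k,\chi_k\rangle u_k$. The remaining components are
$$Q(S-A)\theta RJ_k=J_k+Q[\theta,A]RJ_k .$$
The commutator multiplies each transition by the change in $\theta$. Only transitions with $\theta\ne0$ on at least one side occur. So Lemma 5 applies, and $n\le M^{0.6}+2$.

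Let $r_k'$ be the contribution of the degenerate transitions. Lemma 5(2) and (3.1) give its bound.

Let $r_k$ be the rest. Lemma 5(3) gives its support property, and shows that the change in $\theta$ is at most
$$\frac C{(n+\sqrt M)\log M}+\frac{C(\log M)^2}B .$$
Multiplying this by the bound in Lemma 5(1) gives at most $C(\log M)^{-1/2}$, uniformly in $n\le M^{0.6}+2$. Since $A$ changes the degree by at most two, the same bound holds after summing over degrees. Now use (3.1). ∎

## 5. Several slow modes

Let $\Sigma$ also denote multiplication by $\sum_i\Sigma(k_i)$. Fix $n\ge1$. Call $F\in\mathcal H_n$ *admissible* if it is supported on balanced configurations with all momenta in $\mathcal K$. Put
$$\|F\|_\Sigma^2=\operatorname{Re}\langle F,\Sigma F\rangle=\sum_k\operatorname{Re}\Sigma(k)\,\|a_kF\|^2 .$$
By (4.2), $\|F\|_\Sigma^2=M^{1/2+o(1)}\|F\|_1^2$.

**Proposition 8.** There is a linear map $F\mapsto\widetilde F$ on admissible functions such that, uniformly in $F$:

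1. $(S-A)\widetilde F=\Sigma F-A_-F+\rho$, with $\|\rho\|_{-1}=o(1)\|F\|_\Sigma$.
2. $\|\widetilde F\|_1\le(1+o(1))\|F\|_\Sigma$.
3. $\widetilde F-F$ has degrees in $(n,M^{0.7}]$ and is supported on $\{S\ge\epsilon^{-1}e^{-M}\}$.

*Proof.* **Wick products.** In degrees $n_1,n_2$, the Wick product $\diamond$ is $\binom{n_1+n_2}{n_1}^{1/2}$ times the symmetrised tensor product. Suppose $\eta_k$ has total momentum $k$ and degree at most $M$, and $\psi_k$ has bounded degree. Different $k$ give orthogonal tensors, so
$$\Big\|\sum_k\eta_k\diamond\psi_k\Big\|_{\pm1}^2\le M^C\sum_k\|\eta_k\otimes\psi_k\|_{\pm1}^2 . \tag{5.1}$$

Suppose in addition that $\psi_k\in\mathcal H_{n-1}$, and that all its momenta are strictly smaller in modulus than all those of $\eta_k$. Then (5.1) holds *with equality and with $M^C$ replaced by $1$*. Indeed, the arguments of $\psi_k$ must be the $n-1$ smallest momenta, so different shuffles have disjoint supports.

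**The expansion.** Let $X=\sum_k\chi_k\diamond a_kF$. Since $F$ is balanced, $a_kF$ is supported on $|\omega|\le|k|/\epsilon$. The momenta of $\chi_k$ and $r_k$ are at least $e^{B/3}|k|$. So the equality case applies to both, and
$$\|\chi_k\|\,\|a_kF\|_1\le\epsilon^{-1}e^{-B/3}\|\chi_k\|_1\|a_kF\|. \tag{5.2}$$
In particular, $\|X\|_1\le(1+o(1))\|F\|_\Sigma$.

Each $a_k$ obeys the Leibniz rule for $\diamond$, and $A_+F=\sum_k(A_+u_k)\diamond a_kF$. With (4.3), this gives
$$
\begin{aligned}
(S-A)(F+X)={}&\Sigma F-A_-F-A_0F+\sum_k(r_k+r_k')\diamond a_kF\\
&+\sum_k\chi_k\diamond(S-A)a_kF-Y-\sum_kJ_k^c\diamond a_kF .
\end{aligned}
$$
Here $Y$ collects the terms of $AX$ that annihilate momenta from both $\chi_k$ and $a_kF$. Four of these terms are $o(1)\|F\|_\Sigma$ in $\|\cdot\|_{-1}$:

- For $A_0F$, we have $\|A_0F\|_{-1}\le C\|F\|_1$.
- For the sum with $r_k+r_k'$, use Proposition 7. Apply the equality case of (5.1) to $r_k$, and the general case to $r_k'$.
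- For the sum with $\chi_k$, use (5.1), Lemma 5(1) and (5.2).
- For $Y$, the annihilated tuple contains one of the $n-1$ smallest momenta and one of the others, so it is unbalanced. Thus $Y$ is a degenerate part of $A$ applied to $X$, and Lemma 5(2) applies.

**The last term.** Split $\sum_kJ_k^c\diamond a_kF=f_0+f$, according to whether the created tuple satisfies $|q|\le|k|/\epsilon$ or not. Both pieces are parts of $A_+$ applied to $F$. Lemma 4, (2.1) and (4.1) give
$$\|f_0\|_{-1}^2\le C(\log M)^2\|F\|_1^2,$$
$$\|f\|_*^2\le M^{0.2+o(1)}\|F\|_1^2,\qquad\|A_+^*G^{-1}f\|_{-1}^2\le M^{0.4+o(1)}\|F\|_1^2 .$$
Each bound is $o(\Gamma^{-2})\|F\|_\Sigma^2$.

The function $f$ is supported on $\{S\ge\epsilon^{-2}e^{-M}\}$. Let $v$ be given by Lemma 6 for $f$, and set $\widetilde F=F+X+v$. Then $f$ cancels. Since $\|F\|_1+\|v\|_1=o(1)\|F\|_\Sigma$, all three claims follow. ∎

## 6. Identification of the decay rate

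**Proposition 9.** $\Sigma(k)/\Sigma_*(k)\to1$, uniformly over $M_*\le m(k)\le M$.

*Proof.* We argue along an arbitrary sequence of pairs $(M,L)$ with $M\to\infty$, passing to subsequences as needed. We may assume that the stated range of $k$ is nonempty. Put
$$z(k)=\frac{\Sigma(k)}{\Sigma_*(k)},\qquad\Phi(z)=\frac{1+|z|^2}{2\operatorname{Re}z},\qquad\Phi_j=\max_{M_j\le m(k)\le M}\Phi(z(k)).$$
Since $\Phi(z)=1+|z-1|^2/(2\operatorname{Re}z)$, it suffices to show that $\Phi_{j_*}\to1$.

By (4.2), $1\le\Phi_{j+1}\le\Phi_j\le\Gamma^7$. Hence there is $j<j_*$ with
$$\Phi_j/\Phi_{j+1}\le\Gamma^{7/j_*}\to1 . \tag{6.1}$$
Fix such a $j$ for each $(M,L)$. Call $k\in\mathcal K$ *eligible* if $m(k)\ge\Gamma^{17}M_j$.

**Step 1: the mode-coupling equation.** Let $k$ be eligible. Let $\mathcal Q_k'$ consist of the balanced $q\in\mathcal Q_k$ with $q_{\min}\ge e^B|k|$ and $|q|^2\le e^{-M_j}$. Let $J'$ be the restriction of $J_k$ to $\mathcal Q_k'$. By (2.1),
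$$\|J_k-J'\|_*^2\le C|k|^2\sqrt{M_j}\le C\Gamma^{-8.5}\Sigma_*(k).$$
So (3.2) and (4.2) give $\Sigma(k)=\langle J',RJ'\rangle+o(\operatorname{Re}\Sigma(k))$.

The function $F=\Sigma^{-1}J'$ is admissible, and $A_-F$ has degree one. Proposition 8 therefore gives $RJ'=\widetilde F-RQ\rho$. Hence
$$\langle J',RJ'\rangle=I-\langle R^*J',\rho\rangle,\qquad I=\langle J',F\rangle=p!\,L^{-2}\sum_{q\in\mathcal Q_k'}\frac{|V(q)|^2}{\sum_i\Sigma(q_i)} .$$
Since $\|F\|_\Sigma^2=\operatorname{Re}I$, (3.1) bounds the error by $o(1)\big(\operatorname{Re}I\cdot\operatorname{Re}\langle J',RJ'\rangle\big)^{1/2}$. Thus
$$\Sigma(k)=I+o(\operatorname{Re}I). \tag{6.2}$$

Let $I_*$ be the sum $I$ with $\Sigma_*$ in place of $\Sigma$. On $\mathcal Q_k'$ we have $\sum_i\Sigma_*(q_i)\sim G(|q|^2)$, so $I_*\sim\Sigma_*(k)$.

Choose $q\in\mathcal Q_k'$ at random, with probability proportional to its term in $I_*$. Then choose an index $i$ with probability $w_i=\Sigma_*(q_i)/\sum_l\Sigma_*(q_l)$. Call $k'=q_i$ the *child* of $k$. Put
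$$Z=\frac1{\sum_iw_iz(q_i)},\qquad\zeta=\mathbb EZ=I/I_* .$$
By (6.2),
$$z(k)/\zeta\to1,\qquad\Phi(z(k))/\Phi(\zeta)\to1 . \tag{6.3}$$
By (2.2),
$$\operatorname{Prob}\big(m(k')\le a\,m(k)\big)\to\sqrt a\qquad(0<a<1). \tag{6.4}$$

**Step 2: near-maximisers alternate.** Call a sequence of eligible $k$ *extremal* if $\Phi(z(k))/\Phi_j\to1$.

*Claim.* Suppose $k$ is extremal and $z(k)\to\zeta_\infty$ in the Riemann sphere. Then $\Phi(z(k'))/\Phi_j\to1$ and $z(k')\to1/\zeta_\infty$, in probability.

To prove this, define
$$\Psi(z)=2\Phi_j\operatorname{Re}z-1-|z|^2=(1+|z|^2)\Big(\frac{\Phi_j}{\Phi(z)}-1\Big).$$
For any random variable $W$ we have $\Psi(\mathbb EW)=\mathbb E\Psi(W)+\operatorname{Var}W$. Also $\Psi(z)=|z|^2\Psi(1/z)$. Apply the first identity to $Z$, then the second, and then the first to the average over $i$. With $z'=z(k')$, this yields
$$\Psi(\zeta)=\mathbb E|Z-\zeta|^2+\mathbb E|z'Z-1|^2+\mathbb E\big[|Z|^2\Psi(z')\big].$$
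All three terms are nonnegative, because $m(k')\ge M_j$. By (6.3) and extremality, each is $o(1+|\zeta|^2)$.

If $\zeta_\infty$ is finite, then $Z\to\zeta_\infty$ and $z'Z\to1$ in probability. The inequality
$$|Z|^2\Psi(z')\ge|Zz'|^2\big(\Phi_j/\Phi(z')-1\big)$$
then gives the claim.

If $\zeta_\infty=\infty$, the three terms give in turn $Z/\zeta\to1$, $z'-1/Z\to0$ and $\Psi(z')\to0$ in probability. This again gives the claim.

**Step 3: alternation is impossible.** Let $k$ attain $\Phi_{j+1}$, and write $m=m(k)\ge\Gamma^{20}M_j$. Along a subsequence, $z(k)\to\zeta_\infty$. By (6.1), $k$ is extremal. By (6.4), its child $k'$ is eligible with probability tending to one. Let $k''$ be a child of $k'$.

The Claim holds along every deterministic sequence, so it can be applied conditionally on $k'$. We obtain
$$z(k')\to1/\zeta_\infty,\qquad z(k'')\to\zeta_\infty\qquad\text{in probability}. \tag{6.5}$$

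We now show that the laws of $k'$ and $k''$ overlap. On $\mathcal E=\{x\in\Lambda:m/4\le m(x)\le m/2\}$, define
$$\nu(x)=m^{-1}L^{-d}|x|^{-d}.$$
This measure has bounded total mass. If $3m/4\le m(y)\le m$, the probability that the child of $y$ equals $x\in\mathcal E$ is comparable to
$$\frac1{mL^2}\sum_{q\in\mathcal Q_y',\ q_1=x}\frac{|V(q)|^2}{|y|^2}\,\frac{|x|^2}{|q|^4}\ \asymp\ \nu(x)\big(\Theta_y(x)+o(1)\big). \tag{6.6}$$
For $d=2$ the sum has a single term. For $d=1$ it is a one-dimensional sum, and the terms with $q_2/x\in[1,2]$ give the lower bound.

Let $\mathcal B$ be the set of $x\in\mathcal E$ for which $z(x)$ lies outside a fixed neighbourhood of $1/\zeta_\infty$. By (6.5), $\operatorname{Prob}(k'\in\mathcal B)\to0$. The explicit form of $\Theta_k$ gives $\nu\{\Theta_k<\delta\}\le C\sqrt\delta+o(1)$. So (6.6) with $y=k$ implies $\nu(\mathcal B)\to0$. Then (6.6) with $y=k'$ implies
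$$\operatorname{Prob}\big(k''\in\mathcal B,\ m(k')\ge3m/4\big)\to0 .$$

By (6.4), however, $\operatorname{Prob}(k''\in\mathcal E,\ m(k')\ge3m/4)$ is bounded away from zero. So with probability bounded away from zero, $z(k'')$ lies in the chosen neighbourhood of $1/\zeta_\infty$.

Comparing with (6.5) gives $\zeta_\infty=1/\zeta_\infty$. Since $\operatorname{Re}z(k)>0$, we get $\zeta_\infty=1$. Hence $\Phi_{j_*}\le\Phi_{j+1}=\Phi(z(k))\to1$. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Let $M=\log\min(t,L^2)$. For mean-zero polynomials define the seminorm
$$[f]^2=\frac1{2t}\,\mathbb E\Big|\int_0^tf(u_s)\,ds\Big|^2 .$$
We use three bounds:
$$[f]\le\sqrt t\,\|f\|,\qquad[f]\le C\|f\|_{-1},\qquad\big|[(S-A)v]-\|v\|_1\big|\le2\|v\|/\sqrt t . \tag{7.1}$$
The first follows from stationarity. The second is the Kipnis–Varadhan inequality [16, Chapter 2]. The third is Dynkin's formula, whose martingale has variance $2t\|v\|_1^2$.

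We have $J=L^{-1}\sum_{q\in\mathcal Q_0}W(q):\!u_{q_1}\cdots u_{q_p}\!:$, where $|W|^2$ equals $g^2\cos^22\phi$, $\frac{g^2}4\sin^22\phi$ or $g^2$. As in (2.2), for $s\le1$,
$$p!\,L^{-2}\sum_{q\in\mathcal Q_0,\ |q|^2\le s}|W(q)|^2=cs+O(\sqrt s/L). \tag{7.2}$$
Since $0\notin\Lambda$, the operator $A_-$ kills every element of $\mathcal H_p$ with total momentum zero. Split $J$ into four pieces, according to $q$.

**(a) $|q|^2>e^{-M_*}$.** This piece has $\|\cdot\|_*^2\le C\sqrt{M_*}$. The function $v$ of Lemma 6 is supported on $\{S\ge1/t\}$. By (7.1), the seminorm of this piece is at most $C\Gamma M_*^{1/4}=o(M^{1/4})$.

**(b) $|q|^2<e^{-M}$.** This piece is empty unless $e^{-M}=1/t$. Its seminorm is $O(1)$, by (2.1) and the first bound in (7.1).

**(c) The remaining $q$ that are unbalanced or have $q_{\min}^2<e^{-M}$.** By (2.1), this piece has $\|\cdot\|_{-1}^2\le C$.

**(d) The rest, denoted $J'$.** Then $F=\Sigma^{-1}J'$ is admissible, and $(S-A)\widetilde F=J'+\rho$. By Proposition 9 and (7.2),
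$$\|F\|_\Sigma^2=\operatorname{Re}\langle F,J'\rangle\sim\int_{M_*}^M\frac{c\,dx}{\sqrt{2cx}}\sim\sqrt{2cM}.$$
By Proposition 8,
$$\|\widetilde F\|_1^2=\operatorname{Re}\langle\widetilde F,J'+\rho\rangle\sim\|F\|_\Sigma^2,$$
$$\|\widetilde F\|^2/t\le\|F\|_1^2+\epsilon\|\widetilde F-F\|_1^2=o(\sqrt M).$$
So (7.1) gives $[J']^2\sim\sqrt{2cM}$.

The other three pieces have seminorm $o(M^{1/4})$, which proves the theorem. ∎

### Proof of Theorem 2

Write $\tau=\tau_N$, and let $T_t$ be the Markov semigroup. Fix $\delta\in(0,1)$ and $n\ge1$, and take $M=2\log(N/\delta)$.

Let $F\in\mathcal H_n$ have $\|F\|\le1$ and all momenta in the window $\delta\le N|k|\le1/\delta$. For large $N$ it is admissible. By Proposition 9, $\tau\Sigma=N^2S+o(1)$ on such functions. Apply Lemma 4 to the part of $A_+$ that creates only momenta in the window. By duality,
$$\|A_-F\|_{-1}\le C_{\delta,n}\|F\|_1=o(1)\|F\|_\Sigma . \tag{7.3}$$
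Proposition 8 also gives $\|\widetilde F-F\|=o(1)$.

Put $F_t=e^{-t\tau\Sigma}F$ and $y_t=\widetilde{F_t}-T_{\tau t}\widetilde F$. By Proposition 8,
$$\dot y_t=\tau\mathcal Ly_t+\big(\widetilde{\dot F_t}-\dot F_t\big)+\tau(\rho_t-A_-F_t).$$
Hence
$$\frac12\frac d{dt}\|y_t\|^2\le-\tau\|y_t\|_1^2+o(1)\big(\|y_t\|+\sqrt\tau\|y_t\|_1\big).$$
Since $y_0=0$, we obtain for each fixed $t$, uniformly in $F$,
$$\|T_{\tau t}F-e^{-tN^2S}F\|\to0 . \tag{7.4}$$

For a real Schwartz function $\varphi$, we have $U^N_0(\varphi)=(N/L)^{d/2}\sum_k\hat\varphi(-Nk)u_k$. These coefficients are bounded in $\ell^2$, and their mass outside the window tends to zero with $\delta$, uniformly for large $N$. Truncating the chaos expansion therefore extends (7.4) to $F=e^{iU_0^N(\varphi)}$.

The semigroup $e^{-tN^2S}$ maps this function to a bounded constant times $e^{iU_0^N(e^{t\Delta}\varphi)}$. By the Markov property and induction on the number of times, the joint characteristic functions of $U^N$ differ by $o(1)$ from those of the Ornstein–Uhlenbeck process with generator $-N^2S$. The covariances of that Gaussian process converge to those of the stated limit. ∎

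## 8. Proof of Theorem 3

Let $M=2\log L$ and $\tau=\tau_L=L^2/\sqrt{2cM}$.

### 8.1 The effect of the counterterms

Expand the flux in Hermite polynomials of variance $\sigma^2$. The counterterms make the linear coefficient zero, and the quadratic coefficient equal to $b=\beta\sqrt{2cM/L}$. The cubic coefficient is $g+O(L^{-\alpha})$, and the higher ones are $O(L^{-\alpha})$. So the generator is
$$\mathcal L'=-S+A+bA^{(2)}+\mathcal P,\qquad\mathcal P=\sum_{j\ge3}O(L^{-\alpha})A^{(j)} .$$
Here $A$ is the operator of CB, and the sum is finite. The operator associated with the $j$-th Wick power is
$$A^{(j)}=L^{-(j-1)/2}\sum_{l=1}^j\frac{j!}{l!\,(j+1-l)!}\sum iK\,a_q^*a_\kappa,$$
with the inner sum over $q\in\Lambda^l$ and $\kappa\in\Lambda^{j+1-l}$ of common sum $K$. The domain statements of Section 2.1 hold for $\mathcal L'$ for the same reasons.

Put $s_l(K)=L^{1-l}\sum|q|^{-2}$, summed over $q\in\Lambda^l$ with sum $K$. Then
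$$s_1\le K^{-2},\qquad s_2\le C/|K|,\qquad s_l\le CM\quad(l\ge3).$$
By Cauchy–Schwarz, on degrees at most $M$ the norm of $A^{(j)}$ is at most
$$M^C\max_{l,K}|K|\,(s_ls_{j+1-l})^{1/2}.$$
For $j\ge3$ this is at most $M^{C'}$. Thus $\mathcal P$ has norm $o(1)$ on these degrees.

Now consider a part of $A^{(2)}$ whose longer configurations all have $S\ge s$. Use Cauchy–Schwarz as in Lemma 5, together with
$$L^{-1}\sum_{q_1+q_2=K}(|q|^2+s)^{-1}\le Cs^{-1/2}.$$
This bounds its norm by $M^Cs^{-1/4}$. Consequently, on degrees at most $M$,
$$\text{a part of }bA^{(2)}\text{ with }S\ge\epsilon^{-1}L^{-2}\text{ on one side has norm }\le M^C\epsilon^{1/4}=o(1). \tag{8.1}$$

### 8.2 An energy bound for slow modes

Identify $u_{2\pi j/L}$ with the $j$-th mode of white noise on the unit torus. All our spaces then embed in one $L^2$ space. The operator $\bar S=L^2S$ does not depend on $L$. Put $|F|_1=\|\bar S^{1/2}F\|$.

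Fix a mean-zero polynomial $f$ in finitely many modes, and let $w=(1-\tau\mathcal L')^{-1}f$. Then
$$\|w\|^2+\tau\|w\|_1^2=\operatorname{Re}\langle f,w\rangle, \tag{8.2}$$
and for every polynomial $\varphi$ in the modes of $\Lambda$,
$$\langle f-w,\varphi\rangle=\tau\big\langle w,(S+A+bA^{(2)}+\mathcal P)\varphi\big\rangle . \tag{8.3}$$

Fix $n_0$. Let $\Pi_{\rm s}$ be the projection onto degrees $1,\dots,n_0$ and configurations with $L|\omega|\le1/\epsilon$. On its range, every homogeneous component is admissible, and $\tau\Sigma=(1+o(1))\bar S$.

For $F$ in this range, apply Proposition 8 degree by degree, with coupling $g$ and with coupling $-g$. This gives $\widetilde F^\pm$ with
$$(S\mp A)\widetilde F^\pm=\Sigma^\pm F\mp A_-F+\rho^\pm,$$
and
$$\sqrt\tau\|\rho^\pm\|_{-1}+\|\widetilde F^\pm-F\|=o(1)|F|_1,\qquad\sqrt\tau\|\widetilde F^\pm\|_1\le(1+o(1))|F|_1 .$$
For the last bound, the correctors $X$ of different degrees $n$ have disjoint supports: their configurations contain exactly $n-1$ momenta of modulus at most $1/(\epsilon L)$.

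Take $\varphi=\widetilde F^--\widetilde F^+$ in (8.3). The term $F$ cancels, so $\|\varphi\|=o(1)|F|_1$, and (8.1) applies to $\varphi$. Moreover,
$$(S+A)\varphi=(\Sigma^++\Sigma^-)F-2S\widetilde F^++\rho^++\rho^- .$$
Therefore
$$\big|\tau\langle w,(\Sigma^++\Sigma^-)F\rangle\big|\le\big(2\sqrt\tau\|w\|_1+o(1)\big)|F|_1 .$$
Choosing $F=\Pi_{\rm s}w$ gives
$$|\Pi_{\rm s}w|_1\le\sqrt\tau\|w\|_1+o(1). \tag{8.4}$$

Let $w_\infty$ be the weak $L^2$ limit of $w$ along a subsequence. Since $n_0$ is arbitrary,
$$|w_\infty|_1^2\le\liminf\tau\|w\|_1^2<\infty . \tag{8.5}$$

### 8.3 The limit equation

Let $\bar A$ be the operator associated with $\partial_xU^2$ on the unit torus, without cutoff. The operator $\tau bA^{(2)}$ is $\beta\bar A$ restricted to the modes in $\Lambda$. On the unit torus $|K|\ge2\pi$, so the Cauchy–Schwarz bound of Section 8.1 gives
$$|\langle h,\bar AF\rangle|\le C\sqrt n\,|h|_1|F|_1\qquad\text{for }F\text{ of degree }n. \tag{8.6}$$

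Fix a mean-zero polynomial $F$ in finitely many modes, choose $n_0>\deg F$, and take $\varphi=\widetilde F^-$ in (8.3). By (7.3), (8.1) and (8.2),
$$\langle f-w,F\rangle=\langle w,\bar SF\rangle+\beta\langle\Pi_{\rm s}w,\bar AF\rangle+o(1).$$
The bounds (8.4) and (8.6) let us pass to the limit:
$$\langle w_\infty,(1+\bar S+\beta\bar A)F\rangle=\langle f,F\rangle . \tag{8.7}$$

This equation has at most one mean-zero solution with $|w_\infty|_1<\infty$. The argument is as in [12]. By (8.6) and density, we may take for $F$ the projection of a solution onto degrees at most $n$. Antisymmetry leaves only a boundary term in the real part, bounded by
$$C\sqrt n\,|w_{\infty,n}|_1\,|w_{\infty,n+1}|_1 ,$$
where $w_{\infty,n}$ is the degree-$n$ component. This tends to zero along a subsequence of $n$. Hence
$$\|w_\infty\|^2+|w_\infty|_1^2=\operatorname{Re}\langle f,w_\infty\rangle, \tag{8.8}$$
and uniqueness follows by linearity.

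Comparing (8.2), (8.5) and (8.8) gives $\limsup\|w\|\le\|w_\infty\|$. So $w\to w_\infty$ strongly, along the full sequence.

Extend $\tau\mathcal L'$ by zero on the orthogonal complement of the functions of the modes in $\Lambda$. By density, the resolvents converge strongly to the solution operator of (8.7). Its adjoint is the solution operator with $-\beta$ in place of $\beta$, which is injective. So the limit has dense range, and the Trotter–Kato theorem [9, Chapter III] gives strong convergence of the semigroups.

Finally, consider the stationary Galerkin approximations of
$$\partial_tU=\partial_x^2U+\beta\partial_xU^2+\sqrt2\partial_x\xi .$$
They are known to converge in law to the stationary energy solution [14]. Their resolvents satisfy (8.8) and the Galerkin version of (8.7), so the preceding argument shows that their semigroups have the same strong limit. The Markov property, applied to bounded functions of finitely many modes, then gives the same limiting finite-dimensional distributions. ∎
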